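# Nonlinear stability of Kerr–de Sitter black holes in $H^s$ for every $s>2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that slowly rotating Kerr–de Sitter black holes are asymptotically stable under vacuum perturbations that are small only in $H^s\times H^{s-1}$, for any $s>2$. The same holds for every subextremal Kerr–de Sitter black hole that is mode stable. The best previous result required $s=6$.

## 1. Introduction

We study $\operatorname{Ric}(g)=\Lambda g$ with $\Lambda>0$. The known stability theorems for Kerr–de Sitter black holes are these.

- Hintz and Vasy [HV] proved stability for slow rotation, for smooth data small in a norm with 21 derivatives.
- Fang [F] proved it for data small in $H^6\times H^5$, and remarked that his method should reach $s>9/2$. To my knowledge $s=6$ is the lowest regularity obtained so far.
- Hintz, Petersen and Vasy [HPV] proved stability in the full subextremal range, assuming mode stability, for smooth data small in an unspecified high Sobolev norm.

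Mode stability for large rotation is, to my knowledge, still open. Its scalar analogue is proved in [H2].

We lower the regularity in all three theorems to any $s>2$. This is the threshold for *local* existence in wave coordinates: local existence holds for $s>2$ [KR, ST] and, for $\Lambda=0$, fails at $s=2$ [EL].

### Setting

For $b=(m,\mathbf a)\in(0,\infty)\times\mathbb R^3$ put $a=|\mathbf a|$ and
$$\mu(r)=(r^2+a^2)(1-\Lambda r^2/3)-2mr .$$
The parameter $b$ is *subextremal* if $\mu$ has four distinct real roots $r_-<r_C<r_e<r_c$. Use polar coordinates $(r,\theta,\phi)$ on $\mathbb R^3$ with axis $\mathbf a$, and set
$$\lambda=1+\tfrac{\Lambda a^2}3,\qquad \kappa=1+\tfrac{\Lambda a^2}3\cos^2\theta,\qquad \varrho^2=r^2+a^2\cos^2\theta .$$
In coordinates regular at the future horizons [PV, §1.1], the metric $g_b$ is given by
$$q:=\varrho^2g_b^{-1}(\xi,\xi)=\mu\xi_r^2-2fw\xi_r-\frac{1-f^2}{\mu}w^2+\mathcal K,$$
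$$w=\lambda\big((r^2+a^2)\xi_t+a\xi_\phi\big),\qquad \mathcal K=\kappa\xi_\theta^2+\frac{\lambda^2(a\sin^2\theta\,\xi_t+\xi_\phi)^2}{\kappa\sin^2\theta}.$$
Here $f=f_b(r)$ is smooth, $f(r_e)=-1$, $f(r_c)=1$, and $dt$ is timelike.

Fix a subextremal $b_*$. For nearby $b$, let $f_b$ be $f_{b_*}$ composed with the affine map that matches the horizons. Then $w,\mathcal K,g_b$ are smooth in $b$, also at $\mathbf a=0$. Using the horizon radii of $b_*$, define
$$\Sigma_j=\{r_e-jd\le r\le r_c+jd\}\quad(1\le j\le4),\qquad \Sigma=\Sigma_1 .$$
Here $d>0$ is small, so that $r_e-4d>r_C$ and $dt$ is timelike on $\Sigma_4$. Let $g'(\beta)$ be the derivative of $g_b$ in the direction $\beta$.

**Mode stability (MS) at $b_*$.** Let $h=e^{-izt}\sum_{j\le n}t^jh_j(x)$, with $\operatorname{Im}z\ge0$, be a smooth solution of the linearized Einstein equation on $\mathbb R\times\Sigma_2$ that is an eigentensor of $\mathcal L_{\partial_\phi}$. Then $h=g'(\beta)+\mathcal L_Xg_{b_*}$ on $[0,\infty)\times\Sigma$, for some $\beta\in\mathbb C^4$ and some smooth complex vector field $X$.

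The usual formulation refers to a Killing field $\mathsf T=\partial_t+\mathrm{const}\cdot\partial_\phi$. It says that non-decaying modes of nonzero frequency are pure gauge, and that generalized zero modes are $g'(\beta)$ plus pure gauge. This is Assumption 1.2 of [HPV]. For $\mathbf a=0$ it is the theorem "UEMS" of [HV, §§4, 7].

That formulation implies (MS). Indeed, $h$ is a generalized $\mathsf T$-mode. If its frequency $z'$ is nonzero, its leading coefficient is a mode $\mathcal L_Xg_{b_*}$. The field $Y=(\mathcal L_{\mathsf T}+iz')X$ is Killing, hence commutes with $\mathsf T$, so subtracting $Y/(iz')$ makes $X$ a mode. Then $h-\mathcal L_{t^nX}g_{b_*}$ has lower degree, and we induct.

### The result

Write $h[t]=(h(t),\partial_th(t))$, and let $(\bar g_b,\bar k_b)$ be the data induced by $g_b$ on $\{0\}\times\Sigma$.

**Theorem 1.** *Let $s>2$, and let $b_*$ be subextremal and satisfy (MS). There are $\alpha,\delta_*>0$ and a neighbourhood $\mathcal B$ of $b_*$ with the following property. Let $b_0\in\mathcal B$, let $(\bar g,\bar k)$ solve the constraint equations on $\Sigma$, and put*
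$$\delta_k=\|\bar g-\bar g_{b_0}\|_{H^k(\Sigma)}+\|\bar k-\bar k_{b_0}\|_{H^{k-1}(\Sigma)} .$$
*If $\delta_s\le\delta_*$, then there is a solution $g\in C^0_tH^s\cap C^1_tH^{s-1}$ of $\operatorname{Ric}(g)=\Lambda g$ on $[0,\infty)\times\Sigma$ with these data. There is also $b_\infty$, with $|b_\infty-b_0|\le C\delta_s$, such that*
$$\|(g-g_{b_\infty})[t]\|_{H^\sigma\times H^{\sigma-1}(\Sigma)}\le C_{k,\varepsilon}\,\delta_k\exp\Big(\varepsilon t-\alpha\,\frac{k-\sigma}{k-1}\,t\Big)\tag{1.1}$$
*for all real $k\ge s$ with $\delta_k<\infty$, all $1\le\sigma\le k$, and all $\varepsilon>0$.*

Taking $b_*=(m,0)$ gives an unconditional statement.

**Corollary 2.** *Let $s>2$ and $0<9\Lambda m^2<1$. The conclusions of Theorem 1 hold for all $b_0=(m,\mathbf a)$ with $|\mathbf a|$ sufficiently small.*

Thus $g\to g_{b_\infty}$ exponentially in every $H^\sigma$ with $\sigma<s$, and in particular uniformly. For smooth data all derivatives decay exponentially, however large their initial size. At top order, (1.1) gives only subexponential growth. We make no claim at $s=2$, and we do not prove (MS) for large rotation.

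### Method and inputs

As in [F], we interpolate between a decaying low norm and a slowly growing top norm. Three ingredients bring this down to $s>2$.

1. Constraint damping, in the form of [GCHM], lets us prove linear decay at the energy level $H^1$, with an arbitrarily small loss of derivatives.
2. The top-order estimate needs only $\partial h\in L^2_tL^\infty_x$, and a Strichartz estimate makes the quadratic error superlinear in the $H^1$ norm.
3. We remove non-decaying modes by finite-dimensional gauge sources, as in [HV], but choose the sources forward in time by linear feedback.

Our treatment of trapping is a finite-time version of Dyatlov's argument [D]; a related commutation appears in [M]. We use none of the earlier stability theorems.

Besides (MS) and standard pseudodifferential calculus [T1], we use the following results.

**(A) Smith–Tataru** [ST]; for vector-valued unknowns see also [AIT, §1.2]. Let $\sigma>2$. On $\mathbb R^{1+3}$ consider
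$$G^{\mu\nu}(U)\partial_\mu\partial_\nu U=Q^{\mu\nu}(U)(\partial_\mu U,\partial_\nu U),$$
where $G$ is scalar and uniformly Lorentzian, $G^{00}=-1$, and the coefficients are bounded with all derivatives. Data in a bounded subset of $H^\sigma\times H^{\sigma-1}$ have unique solutions on a common time interval in the class $U\in C^0H^\sigma\cap C^1H^{\sigma-1}$, $\partial U\in L^2L^\infty$. These norms are uniformly bounded, and higher regularity persists.

**(B) Strichartz** [MSS]. For a wave operator $L$ with smooth coefficients on $[0,T]\times\mathbb T^3$ and $\sigma>1$,
$$\|h\|_{L^2L^\infty}\lesssim\|h[0]\|_{H^\sigma\times H^{\sigma-1}}+\|Lh\|_{L^1H^{\sigma-1}} .$$

**(C) Products and commutators** [T2, Chs. 3–4]. We use Moser's product and composition estimates, and the Kato–Ponce estimate
$$\|[\langle D\rangle^{\sigma-1},p]\partial_jv\|_{L^2}\lesssim\|p\|_{\rm Lip}\|v\|_{H^{\sigma-1}}+\|p\|_{H^\sigma}\|v\|_{L^\infty}\qquad(\sigma\ge1).$$
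We also use Calderón's estimate $\|[Y,p]\|_{L^2\to H^1}\lesssim\|p\|_{\rm Lip}$ for $Y$ of order $0$.

**(D) Hennion** [He]. Let $X$ embed compactly in a Banach space $X_0$, and let $S$ be bounded on both. If $\|Su\|_X\le\frac12\|u\|_X+C\|u\|_{X_0}$, then the essential spectral radius of $S$ on $X$ is at most $\frac12$.

## 2. The reduced equation

Place $\Sigma_4$ in a flat torus $\mathbb T^3$ and identify tensors with their Cartesian components. Extend $g_b$, smoothly in $b$, to a stationary Lorentzian metric on $\mathbb R\times\mathbb T^3$ with spacelike slices.

Let $\|\cdot\|_\sigma$ be the norm of $\mathcal H^\sigma=H^\sigma(\mathbb T^3)\times H^{\sigma-1}(\mathbb T^3)$, and let $\langle T\rangle=1+T$. All constants are uniform for $b$ in a small ball around $b_*$. A constant $C_T$ may depend on $T$, whereas $C$ does not.

Beyond the horizons $r$ is strictly monotone along causal curves. Hence there is $T_*$ such that, for all metrics uniformly close to $g_{b_*}$:

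> **(Caus)** Past-directed causal curves cannot leave any $\Sigma_j$. Those starting in $\Sigma_3$ enter $\Sigma$ within time $T_*$.

Fix radial cutoffs $0\le\chi,\chi_1\le1$ supported in the interior of $\Sigma_3$, with $\chi=1$ near $\Sigma_2$ and $\chi_1=1$ near $\operatorname{supp}\chi$.

A *control* is a pair $c=(\beta(t),\Theta)$ consisting of a smooth $\mathbb R^4$-valued function and a smooth one-form, both vanishing near $t=0$. Given $b$ and $c$, put
$$\tilde g=g_{b+\beta(t)},\qquad g=\tilde g+h,\qquad Z_\mu=g_{\mu\nu}g^{\kappa\lambda}\big(\Gamma(g)-\Gamma(\tilde g)\big)^\nu_{\kappa\lambda}-\Theta_\mu .$$
We solve
$$-2(\operatorname{Ric}(g)-\Lambda g)+\mathcal L_{Z^\sharp}g+\mathsf EZ=\mathcal E_{b+\beta(t)},\tag{2.1}$$
$$\mathsf EZ=\gamma\big(dt\otimes Z+Z\otimes dt-g^{-1}(dt,Z)\,g\big).$$
Here $\mathcal E_b=-2(\operatorname{Ric}(g_b)-\Lambda g_b)$ vanishes on $\Sigma_4$, and the constant $\gamma>0$ is fixed in Lemma 5.

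Equation (2.1) is a quasilinear wave system with principal part $g^{\mu\nu}\partial_\mu\partial_\nu h$. It is solved by $(h,c)=0$. Write $\hat h=h-\frac12(\operatorname{tr}h)g_b$. On $\Sigma_4$ the linearization at $(h,c)=0$ is
$$-2(D\!\operatorname{Ric}-\Lambda)\big(h+g'(\beta(t))\big)+\mathcal L_{Z_1^\sharp}g_b+\mathsf EZ_1=0,\qquad Z_1=\operatorname{div}\hat h-\Theta .\tag{2.2}$$
For $c=0$ we write the linearized equation as $L_bh=0$. On $\Sigma_4$,
$$L_bh=\nabla^\mu\nabla_\mu h+\mathsf E\operatorname{div}\hat h+(\text{order }0).$$
Define $S_b(t)u=\chi h[t]$, where $L_bh=0$ and $h[0]=u$. By (Caus), for $t\ge T_*$ this depends only on $u|_\Sigma$. Consequently
$$S_b(t)S_b(t')=S_b(t+t')\qquad(t\ge T_*,\ t'\ge0).\tag{2.3}$$

**Lemma 3.** *Let $g\in C^0H^\sigma\cap C^1H^{\sigma-1}$, $\sigma>2$, solve (2.1) on $[0,T]\times\Sigma$. Suppose that $g$ is uniformly close to $g_{b_*}$ and $\partial g\in L^2L^\infty$. If the constraint equations and $Z=0$ hold at $t=0$, then $Z=0$ and $\operatorname{Ric}(g)=\Lambda g$ throughout.*

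*Proof.* The equation gives $\partial^2g\in C^0L^2$, so $Z\in C^0H^1\cap C^1L^2$. As usual, the constraints and (2.1) give $\partial_tZ=0$ at $t=0$. The Bianchi identity holds in distributions by approximation, and yields
$$\nabla^\mu\nabla_\mu Z+\operatorname{Ric}(Z^\sharp,\cdot)+\operatorname{div}\widehat{\mathsf EZ}=0 .$$
Put $\Omega=1+|\partial g|$. Then $|Z|\lesssim\Omega$, and (2.1) gives $|\operatorname{Ric}|\lesssim|\partial Z|+\Omega^2$. The only other second derivatives of $g$ in the coefficients occur through
$$2g^{\mu\nu}\partial_\mu\Gamma_{\lambda\nu\kappa}=g^{\mu\nu}\partial_\mu\partial_\nu g_{\lambda\kappa}+\partial_\kappa Z_\lambda-\partial_\lambda Z_\kappa+O(\Omega^2).$$
By (2.1) this is also $O(|\partial Z|+\Omega^2)$. Hence
$$|g^{\mu\nu}\partial_\mu\partial_\nu Z|\lesssim\Omega|\partial Z|+\Omega^2|Z|,\qquad \Omega^2\in L^1L^\infty .$$
The lateral boundaries are outflow boundaries. The energy inequality, justified by Friedrichs mollification, and Gronwall's lemma give $Z=0$. ∎

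## 3. Null geodesics

A *ray* is a null geodesic of $g_b$ together with its parallel tangent covector $\xi$. We parametrize rays by $t$, denote $d/dt$ by a dot, and put $\omega=|g_b^{-1}(dt,\xi)|\approx|\xi|$. Each half of the null cone is identified with $T^*\mathbb T^3\setminus0$ and carries its Poisson bracket.

The geometry behind the next lemma is known [V, PV]. We prove it in the form we need.

**Lemma 4.** *There are $\nu>0$, conic open sets $\mathcal O\Subset\mathcal O'$ in the null cone over $\Sigma$, and smooth real time-independent functions $\Phi,\ell$ on the null cone over $\Sigma_3$ and $\psi$ on $\mathcal O'$. They are homogeneous of degrees $1,0,0$ respectively and satisfy*
$$\dot\Phi=-\ell\,\Phi,\qquad \{\Phi,\psi\}\ge1\ \text{ on }\mathcal O' .$$
*Every ray that stays in $\Sigma_3$ for $0\le t\le T$ satisfies:*

*(a) $\omega(T)\le C\omega(0)$;*

*(b) $\exp(-\int_0^T\ell\,dt)\le Ce^{-\nu T}$;*

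*(c) either $\omega(T)\le Ce^{-\nu T}\omega(0)$, or at time $T/2$ the ray lies in $\mathcal O\cap\{|\psi|\le Ce^{-\nu T}\}$.*

*Proof.* By symmetry we consider the future cone. We treat $b$ as an additional variable throughout. A prime denotes the Hamilton derivative $\frac12H_q=\varrho^2\omega\,d/dt$.

*Step 1: redshift.* The quantities $\xi_t$, $a\xi_\phi$, $\mathcal K$ and $\iota=(\xi_t^2+\mathcal K)^{1/2}$ are conserved, and $\omega\approx|\xi_r|+\iota$.

Suppose $|\xi_r|\ge C_0\iota$ with $C_0$ large. Then $q=0$ gives $|\mu|\lesssim C_0^{-1}$, so $r$ is close to a horizon. Moreover
$$\varrho^2\omega=-f\lambda(r^2+a^2)\xi_r+O(\iota),\qquad \xi_r'=-\tfrac12\mu_r\xi_r^2+O(\iota|\xi_r|).$$
The first identity shows that $\xi_r$ has the sign of $\mu_r$. The second then gives $\frac d{dt}|\xi_r|\le-c|\xi_r|$.

So each ray consists of an initial segment on which $|\xi_r|\ge C_0\iota$ and $\omega$ decays exponentially, followed by a segment in $\mathcal N=\{|\xi_r|\le C_0\iota\}$, where $\omega\approx\iota$. Either segment may be empty. This proves (a).

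*Step 2: radial motion.* Let $y=r'=\mu\xi_r-fw$ and $R(r)=w^2-\mu\mathcal K$. Since $\mu q=y^2-R$, rays satisfy
$$y^2=R(r),\qquad y'=\tfrac12R_r(r).$$
For $\iota>0$, the polynomial $R$ is a quartic with positive leading coefficient and no cubic term. If $\mathcal K=0$, then $w=\lambda\varrho^2\xi_t$ has no positive zero. It follows that $R>0$ wherever $r>0$ and $\mu<0$. It also follows that a multiple zero $r_0$ in the radial range of $\Sigma_4$ has $\mathcal K>0$ and $\mu(r_0)>0$.

At such a zero, the absence of a cubic term gives
$$R=(r-r_0)^2Q,\qquad Q=c_1(r^2+2r_0r+c_2),\quad c_1>0 .$$
Thus $Q$ is increasing for $r>0$. It is positive at the inner edge of $\Sigma_4$, hence on all of $\Sigma_4$.

Let $\mathcal C$ be the set of values of the conserved quantities for which such an $r_0$ exists and $w(r_0)<0$. It is compact modulo dilations. On $\mathcal C$ we have $w^2=R+\mu\mathcal K>0$ throughout $[r_e,r_c]$, so $w<0$ there.

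Near $\mathcal C$, continue $r_0$ as a nondegenerate critical point of $R$. Write $R=R(r_0)+\zeta^2$, where $\zeta=(r-r_0)\sqrt Q$ and $Q>0$, and put $\Phi_\pm=y\mp\zeta$. Then
$$\Phi_+\Phi_-=R(r_0),\qquad \Phi_\pm'=\mp\zeta_r\Phi_\pm,\qquad\{\Phi_+,\Phi_-\}=2\mu\zeta_r .\tag{3.1}$$
On the trapped set $K=\{\Phi_+=\Phi_-=0\}$ we have $\zeta_r\approx\iota$. The bracket in (3.1) is the spacetime bracket. On $K$ it equals the bracket on the cone, because $H_q\Phi_\pm=0$ there.

*Step 3: a global defining function.* Let $\Gamma=\{\Phi_+=0\}$. On $\Gamma$ we have $r'=\zeta$, so rays in $\Gamma$ move towards $r_0$ in the past.

At both horizons $y$ and $-fw$ have the same sign on $\Gamma$, so $|y-fw|\gtrsim\iota$ near them. The equation $q=0$ gives $(y-fw)\xi_r=O(\iota^2)$. Hence $|\xi_r|\lesssim\iota$ on $\Gamma$ near the horizons, and away from them this is automatic.

Thus $\Gamma$ is closed in the sphere bundle, and its rays tend to $K$ as $t\to-\infty$. By (3.1), $d\Phi_+\ne0$ on $K$, and hence on all of $\Gamma$ by transport along the flow.

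The sphere bundle over the open shell is homotopy equivalent to $S^2\times S^2$, so it is simply connected. The closed hypersurface $\Gamma$ therefore has a global defining function $\Phi$, which we extend homogeneously of degree one. Since $\Gamma$ is invariant, $\dot\Phi=-\ell\Phi$ with $\ell$ smooth. Near $K$ the ratio $\Phi/\Phi_+$ is smooth and nonzero.

Enlarge $C_0$ so that $\Gamma$ lies in the interior of $\mathcal N$. Let $\mathcal O\Subset\mathcal O'$ be small neighbourhoods of $K$. Let $\psi$ be a locally constant multiple of $\Phi_-/\iota$ such that $\{\Phi,\psi\}\ge1$.

*Step 4: long rays stay near $K$.* Suppose a ray stays in $\mathcal N$, over $\Sigma_3$, for all $t\in\mathbb R$. If $r$ were not constant, $R$ would vanish at $\inf r$ and $\sup r$ and be positive somewhere between. As $R>0$ at both edges of the shell, $R$ would have four positive roots counted with multiplicity. This is impossible, since the roots sum to zero.

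So $r$ is a constant multiple zero of $R$. Also $w<0$ there, because $(r^2+a^2)\partial_t+a\partial_\phi$ is future timelike where $\mu>0$. The ray therefore lies in $K$.

By compactness, any ray segment in $\mathcal N$ lies in $\mathcal O$, except during initial and final intervals of uniformly bounded length.

Now (b) follows. On the initial segment of Step 1 we have $|\Phi|\approx\omega$, which decays exponentially. In $\mathcal O$ we have
$$\ell=\frac{\zeta_r}{\varrho^2\omega}-\frac d{dt}\log|\Phi/\Phi_+|,\qquad \frac{\zeta_r}{\varrho^2\omega}\ge c>0 .$$

For (c) we may assume $T$ is large. If the initial segment has length at least $T/4$, the first alternative holds. Otherwise the ray lies in $\mathcal O$ during $[T/2,T-C]$. There $|\psi|$ is bounded and grows exponentially by (3.1), which gives the second alternative. ∎

The geometric optics amplitudes $A\in S^2T^*$ of $L_b$, with the scalar density factor removed, solve
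$$\nabla_{\xi^\sharp}A+\tfrac12\mathsf E\big(\hat A(\xi^\sharp,\cdot)\big)=0 .\tag{3.2}$$
At the trapped set, related structure is used in [H1, HV, HPV]. Here we bound the amplitudes along all rays.

**Lemma 5.** *Fix $\gamma\ge2\sup|\dot\omega/\omega|$. Along rays in $\Sigma_3$, solutions of (3.2) satisfy $|A(T)|\le C\langle T\rangle^6|A(0)|$.*

*Proof.* The one-form $z=\hat A(\xi^\sharp,\cdot)$ satisfies, on the future cone,
$$\nabla_{\xi^\sharp}z=-\tfrac\gamma2\big(\omega z+z(\xi^\sharp)\,dt\big).$$
On $\{z=0\}$, equation (3.2) is parallel transport. Hence (3.2) preserves the filtration
$$\mathbb R\,\xi\otimes\xi\ \subset\ \xi\otimes_s\xi^\perp\ \subset\ \xi\otimes_sT^*\ \subset\ \{z=0\}\ \subset\ \{z\in\mathbb R\xi\}\ \subset\ \{z(\xi^\sharp)=0\}\ \subset\ S^2T^* .$$

Put $x=\omega(t)/\omega(0)$. Up to bounded factors, parallel transport multiplies norms on $\mathbb R\xi$, $\xi^\perp/\xi$ and $T^*/\xi^\perp$ by $x$, $1$ and $x^{-1}$. The fourth quotient of the filtration embeds in the symmetric forms on the Euclidean plane $\xi^\perp/\xi$. On the last three quotients the size of $A$ is measured by $z/\omega$. The growth factors on the seven quotients are therefore
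$$x^2,\quad x,\quad1,\quad1,\quad e^{-\gamma t/2},\quad e^{-\gamma t/2}x^{-1},\quad e^{-\gamma t}x^{-2}.$$
All are bounded, on every subinterval, by Lemma 4(a) and the choice of $\gamma$.

In a smooth splitting of the filtration, (3.2) is block triangular with bounded coefficients. Six applications of Duhamel's formula finish the proof. ∎

## 4. High-frequency linear estimates

**Proposition 6.** *Let $\sigma\ge1$.*

*(i) For all $T\ge0$,*
$$\|S_b(T)u\|_\sigma\le C\langle T\rangle^6\|u\|_\sigma+C_T\|u\|_{\sigma-1}.$$

*(ii) For every sufficiently large $T$ there are Banach spaces $\mathcal H^{\sigma+1}\subset X_b^\sigma\subset\mathcal H^\sigma$, with embeddings uniform in $b$ and with smooth data dense, such that*
$$\|S_b(T)u\|_{X_b^\sigma}\le\tfrac12\|u\|_{X_b^\sigma}+C_T\|u\|_{\sigma-1}.$$

*Proof.* Let $\xi_t=\tau_\pm(x,\xi)$ be the two halves of the null cone. We quantize symbols on the cone as diagonal operators on pairs $U=(U_+,U_-)$. In this proof $\|U\|$ denotes the $L^2$ norm.

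*Step 1: half waves.* The standard decoupling [T1, Ch. IX] gives a pseudodifferential operator $\mathcal D:\mathcal H^\sigma\to L^2$, invertible after adjusting lower-order terms, such that $U=\mathcal Dh[t]$ has the form
$$U_\pm=n_\pm(x,D)\big(\partial_t-i\tau_\mp(x,D)\big)\langle D\rangle^{\sigma-1}h+\text{lower order}.\tag{4.1}$$
The equation $L_bh=0$ becomes $\partial_tU=\mathbf AU$, with $\mathbf A$ block diagonal modulo smoothing operators. If $\tau$ is a self-adjoint quantization of $(\tau_+,\tau_-)$, then $\mathbf A-i\tau$ has order $0$.

Choose the positive scalar symbols $n_\pm$ so that, on a half wave, $U$ equals $|\det g_b|^{1/4}\omega^{\sigma-1/2}h$ to leading order, up to a phase. Write $L_b$ as the scalar wave operator plus $2B^\mu\partial_\mu$ plus terms of order zero. The principal symbol of $\mathbf A-i\tau$ is then
$$(\sigma-\tfrac12)\frac{\dot\omega}\omega-\frac{B^\mu\xi_\mu}{g_b^{-1}(dt,\xi)}+(\text{imaginary scalar}).$$
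Indeed, for $B=0$ and $\sigma=\frac12$ the symbol is scalar. Its real part vanishes because the conserved Klein–Gordon charge is $\pm(\|U_+\|^2-\|U_-\|^2)$ to leading order. The first term comes from the weight $\omega^{\sigma-1/2}$. The second comes from solving $-g_b^{-1}(\xi,\xi)+2iB^\mu\xi_\mu=0$ for $\xi_t$, and it is the generator of (3.2).

By Egorov's theorem, $\mathcal U(t)=e^{t\mathbf A}$ equals $e^{it\tau}\mathcal G_t$ with $\mathcal G_t$ of order $0$. By Lemmas 4(a) and 5, its principal symbol satisfies
$$|G_t|\le C\langle t\rangle^6\big(\omega(t)/\omega(0)\big)^{1/2}\tag{4.2}$$
on rays that stay in $\Sigma_3$ during $[0,t]$. By (Caus), these include all rays ending in $\operatorname{supp}\chi_1$.

An operator $P$ of order $0$ with principal symbol bounded by $M$ satisfies $\|PU\|\le2M\|U\|+C_P\|U\|_{H^{-1}}$. Hence
$$\|\chi_1\mathcal U(T)U\|\le C\langle T\rangle^6\|U\|+C_T\|U\|_{H^{-1}} .\tag{4.3}$$
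The operator $\hat\chi=\mathcal D\chi\mathcal D^{-1}$ equals $\chi$ modulo order $-1$, and $\hat\chi(1-\chi_1)$ is smoothing. So (4.3) proves (i).

*Step 2: commuting with $\Phi$.* Extend $\Phi$ and $\ell$ to the torus, and let $\hat\Phi$ be a self-adjoint quantization of $\Phi$. Then $V(t)=\hat\Phi\,\mathcal U(t)U$ solves
$$\partial_tV=(\mathbf A-\operatorname{Op}\ell)V+(R_0+R_1)\,\mathcal U(t)U .$$
Here $R_j$ has order $j$ and is block diagonal modulo smoothing operators, and $R_1$ is microsupported outside the interior of $\Sigma_3$.

The propagator $\mathcal U_\ell$ of $\mathbf A-\operatorname{Op}\ell$ has the same form as $\mathcal U$, with an extra factor $\exp(-\int\ell)$ in its symbol. By (Caus), $\chi_1\mathcal U_\ell(t)R_1$ is smoothing for $t\ge0$. By Lemma 4(b), the principal symbol of $e^{-iT\tau}\chi_1\mathcal U_\ell(T-t)R_0\,\mathcal U(t)$ is at most $C\langle T\rangle^{12}e^{-\nu(T-t)}$. Duhamel's formula gives
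$$\|\hat\Phi\chi_1\mathcal U(T)U\|\le C\langle T\rangle^6e^{-\nu T}\|\hat\Phi U\|+C\langle T\rangle^{12}\|U\|+C_T\|U\|_{H^{-1}} .\tag{4.4}$$
Here we estimated the commutator $[\hat\Phi,\chi_1]$ as in (4.3). We also used the interpolation inequality $\|\hat\Phi U\|_{H^{-1}}\le\epsilon\|\hat\Phi U\|+C_\epsilon\|U\|_{H^{-1}}$.

*Step 3: an uncertainty principle.* Let $\eta=Ce^{-\nu T}$ be the bound on $|\psi|$ in Lemma 4(c). Fix a symbol $0\le\mathsf a_0\le1$ supported in $\mathcal O'$ and equal to $1$ on $\mathcal O$. Fix $0\le\chi_0\le1$ supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Put
$$\mathsf a=\mathsf a_0\,\chi_0(\psi/\eta),\qquad\mathsf m=\mathsf a_0^2\arctan(\psi/\eta).$$
Since $\{\Phi,\psi\}\ge1$, we have $\mathsf a^2\le5\eta(\{\Phi,\mathsf m\}+C)$.

For a self-adjoint quantization $\hat{\mathsf m}$ we have $|\langle[\hat\Phi,\hat{\mathsf m}]W,W\rangle|\le2\|\hat\Phi W\|\|\hat{\mathsf m}W\|$. As $|\mathsf m|\le2$, Gårding's inequality gives
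$$\|\operatorname{Op}(\mathsf a)W\|\le C\eta^{1/2}\big(\|W\|+\|\hat\Phi W\|\big)+C_T\|W\|_{H^{-1}} .\tag{4.5}$$

Split
$$\chi_1\mathcal U(T)=\chi_1\mathcal U(T/2)\operatorname{Op}(\mathsf a)\,\mathcal U(T/2)+\chi_1\mathcal U(T/2)(1-\operatorname{Op}\mathsf a)\,\mathcal U(T/2).$$
For the first term, apply (4.5) with $W=\chi_1\mathcal U(T/2)U$, together with (4.3) and (4.4). For the second, Lemma 4(c) and (4.2) bound the symbol by $C\langle T\rangle^6e^{-\nu T/2}$. Thus
$$\|\chi_1\mathcal U(T)U\|\le C\langle T\rangle^{18}e^{-\nu T/2}\big(\|U\|+\|\hat\Phi U\|\big)+C_T\|U\|_{H^{-1}} .\tag{4.6}$$

Let $X_b^\sigma$ be the completion of the smooth data in the norm
$$\|\mathcal Du\|+e^{-\nu T/4}\|\hat\Phi\mathcal Du\| .$$
Multiplication by $\chi$ is bounded in this norm uniformly in $T$, because $[\hat\Phi,\hat\chi]$ has order $0$. So (4.4) and (4.6) give (ii) with leading constant $C\langle T\rangle^{18}e^{-\nu T/4}$. This is at most $\frac12$ for large $T$. ∎

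## 5. Nonlinear estimates on finite time intervals

Fix $s_1$ with
$$2<s_1<\min\{3,\,(s+2)/2\}.$$

**Proposition 7.** *Fix $T$ and a finite-dimensional space of controls on $[0,T]$. If $\delta=\|u\|_{s_1}+|c|$ is small enough, then (2.1) has a solution with $h[0]=u$, $h[\cdot]\in C^0\mathcal H^{s_1}$ and $\partial h\in L^2L^\infty$. It is the unique limit of smooth solutions and obeys finite propagation speed. Let $h^{\rm lin}$ solve the linearized equation with the same $u$ and $c$. Then, for every $\sigma\ge1$,*
$$\sup_t\|h[t]\|_\sigma\le C_T(\|u\|_\sigma+|c|),\tag{5.1}$$
$$\sup_t\|(h-h^{\rm lin})[t]\|_{s_1-1}\le C_T\,\delta\,(\|u\|_{s_1-1}+|c|).\tag{5.2}$$
*If $\delta$ is small depending also on $\sigma$, then*
$$\|\chi h[T]\|_\sigma\le C\langle T\rangle^6\|u\|_\sigma+C_T(\|u\|_{\sigma-1}+|c|),\tag{5.3}$$
*where $C$ depends neither on $T$ nor on the space of controls.*

*Proof.* Implicit constants may depend on $T$, $\sigma$ and the space of controls.

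*Existence.* Put $h=\delta h_1$ and $c=\delta c_1$. The equation for $h_1$ has coefficients smooth in $(t,x,b,\delta,c_1,h_1)$, including at $\delta=0$. Its lower-order part is a quadratic polynomial in $\partial h_1$.

Adjoin $t,x,b,\delta,c_1$ as unknowns; each is annihilated by $g^{\mu\nu}\partial_\mu\partial_\nu$. Multiply the terms of degree less than two in the derivatives by powers of $\partial_tt=1$. After cutting off the data and coefficients we obtain a system as in (A), with data bounded independently of $\delta$. The $L^2L^\infty$ bound keeps the solution away from the coefficient cutoffs for a uniform time.

For smooth data, finite propagation speed and finitely many iterations now give a solution on $[0,T]$ with
$$\sup_t\|h[t]\|_{s_1}+\|\Omega\|_{L^2(0,T)}\lesssim\delta,\qquad\Omega(t):=\|h\|_{L^\infty}+\|\partial h\|_{L^\infty}+|c| .$$
For rough data we pass to the limit by compactness. The limit is unique by (A), and it inherits finite propagation speed. It suffices to prove the estimates for smooth solutions.

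*Proof of (5.1).* After division by $g^{00}$, equation (2.1) reads
$$(g_b^{00})^{-1}L_bh=F:=N_1+p^{j\mu}\partial_j\partial_\mu h+N_2,$$
where $j$ is a spatial index. The term $N_1$ is smooth and linear in $c$. The $p^{j\mu}$ are real scalar functions of $(t,x,b,c,h)$ that vanish at $(c,h)=0$. The term $N_2$ is a quadratic form in $(c,h,\partial h)$ with coefficients smooth in $(t,x,b,c,h)$.

We have $\|p\|_{L^\infty}+\|\partial p\|_{L^\infty}\lesssim\Omega$. Put $v=\langle D\rangle^{\sigma-1}h$. By (C),
$$\big\|\langle D\rangle^{\sigma-1}F-p^{j\mu}\partial_j\partial_\mu v\big\|_{L^2}\lesssim|c|+(\Omega+\Omega^2)(\|h[t]\|_\sigma+|c|).\tag{5.4}$$
The basic energy estimate for $v$ with respect to $g$, and Gronwall's lemma, give (5.1).

*Proof of (5.2).* Take $\sigma=s_1-1>1$. Write $p\,\partial_j\partial h=\partial_j(p\,\partial h)-\partial_jp\,\partial h$. Moser's estimates give
$$\|F-N_1\|_{H^{\sigma-1}}\lesssim(\|h\|_{L^\infty}+|c|)\,\|h[t]\|_{s_1}+(\Omega+\Omega^2)(\|h[t]\|_\sigma+|c|).$$
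Therefore
$$\|F-N_1\|_{L^1H^{\sigma-1}}\lesssim\delta\,\big(\|h\|_{L^2L^\infty}+\|u\|_\sigma+|c|\big).$$
Insert this in (B) and absorb the small term. This gives $\|h\|_{L^2L^\infty}\lesssim\|u\|_\sigma+|c|$. The linear energy estimate for $h-h^{\rm lin}$ now gives (5.2).

*Proof of (5.3).* Put $U(t)=\mathcal Dh[t]$ and $W(t)=\chi_1\mathcal U(T-t)U(t)$. Then
$$\frac d{dt}\|W\|_{L^2}^2=2\operatorname{Re}\big\langle\mathcal D(0,F),\,Q_tU\big\rangle,\qquad Q_t=\mathcal U(T-t)^*\chi_1^2\,\mathcal U(T-t).$$
By Egorov's theorem, $Q_t$ is a self-adjoint operator of order $0$, block diagonal modulo smoothing operators. Insert (4.1) and write $\tau_\pm=\sum_j(\tau_\pm\xi_j/|\xi|^2)\xi_j$. This gives
$$\frac d{dt}\|W\|_{L^2}^2=2\operatorname{Re}\big\langle\langle D\rangle^{\sigma-1}F,\ Y^\lambda\partial_\lambda v+v_1\big\rangle,\qquad\|v_1\|_{H^1}\lesssim\|v[t]\|_1,$$
where the $Y^\lambda(t)$ are self-adjoint operators of order $0$, smooth in $t$.

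Call a quantity *negligible* if it is $O\big(\delta(\|u\|_\sigma+|c|)^2\big)$. The time integral of $\langle p\,\partial_j\partial_\mu v,v_1\rangle$ is negligible by integration by parts. For one coefficient $p$ and one operator $Y$, set
$$I_{\mu\nu\lambda}=\int_0^T\operatorname{Re}\langle p\,\partial_\mu\partial_\nu v,\,Y\partial_\lambda v\rangle\,dt .$$
Integrate by parts in $x^\mu$ and commute $Y$ with $p$ using Calderón's estimate. This shows that $I_{\mu\nu\lambda}+I_{\mu\lambda\nu}$ is negligible, provided neither term contains $\partial_t^2v$. The boundary terms in time are negligible because $\|p\|_{L^\infty}\lesssim\delta$.

In particular $I_{j00}$ is negligible. If at most one index is $0$, then $I$ is symmetric in its first two indices and, modulo negligible terms, antisymmetric in its last two. An array with both symmetries vanishes, so these terms are negligible as well.

Together with (5.4) we obtain
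$$\|\chi_1U(T)\|_{L^2}^2\le\|\chi_1\mathcal U(T)U(0)\|_{L^2}^2+C_T\delta(\|u\|_\sigma+|c|)^2+C_T|c|(\|u\|_\sigma+|c|).$$
Take $C_T\delta\le1$, apply (4.3), and pass from $\chi_1$ to $\hat\chi$ as before. The smoothing error is bounded by a multiple of $\|h[T]\|_0$. By (5.2) it would suffice to take $\sigma\ge s_1-1$; for all $\sigma\geq1$ we have directly $\|F\|_{L^1H^{-1}}\lesssim|c|+\delta\|u\|_1$, so $\|h[T]\|_0\lesssim\|u\|_0+|c|+\delta\|u\|_1$. This proves (5.3). ∎

## 6. Stabilizing the linear flow

Fix $T_0\ge T_*+2$ such that Proposition 6(ii) holds for $\sigma=1$ and $\sigma=2$. Write $S_b=S_b(T_0)$ and $S=S_{b_*}$.

### The non-decaying modes

By (D), the generalized eigenvectors of $S$ in $X^1_{b_*}$ with eigenvalues of modulus at least $1$ span a finite-dimensional space $E$. Let $\Pi$ be the spectral projection onto $E$. Then $S^n(1-\Pi)$ decays exponentially on $X^1_{b_*}$.

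The elements of $E$ are smooth. To see this, let $u$ be smooth and $\sigma\ge1$, and apply (D) to a power $S^j$ on $X^\sigma_{b_*}$. We obtain $v_\sigma\in\mathcal H^\sigma$, a finite sum of generalized eigenvectors with eigenvalues of modulus at least $1$, such that $S^{jn}(u-v_\sigma)\to0$. Then $v_\sigma-\Pi u$ is also such a sum, and its orbit tends to zero. Hence $\Pi u=v_\sigma$ for every $\sigma$. Finally $E=\Pi(C^\infty)$ by density.

By (2.3), the operators $S_{b_*}(t)$, $t\ge T_*$, act invertibly on $E$. They extend to a group $e^{tG}$ on $E$, and the spectrum of $G$ lies in $\{\operatorname{Re}\ge0\}$. For $v\in E$, the formula $h_v[t]=e^{tG}v$ defines a solution of $L_{b_*}h_v=0$ on $\mathbb R\times\Sigma_2$. Rotations about the axis also act on $E$ and commute with $G$. Define
$$E_0=\{v\in E:\ \operatorname{div}\hat h_v=0\text{ on }\mathbb R\times\Sigma\}.$$

### Removing $E_0$ by a control

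Let $v\in E_0$. The one-form $\operatorname{div}\hat h_v$ solves a homogeneous wave equation, so by (Caus) it vanishes on $\mathbb R\times\Sigma_2$. Thus $h_v$ is a finite sum of solutions to which (MS) applies. Hence
$$h_v=g'(\beta_v)+\mathcal L_{X_v}g_{b_*}\quad\text{on }[0,\infty)\times\Sigma .$$
From now on we work with real $v$, and we choose $\beta_v,X_v$ real and linear in $v$.

Let $\varsigma(t)$ be smooth, equal to $0$ near $(-\infty,1]$ and to $1$ near $[2,\infty)$. Put
$$k_v=\varsigma g'(\beta_v)+\mathcal L_{\varsigma X_v}g_{b_*},\qquad c(v)=\big(\varsigma\beta_v,\ -\operatorname{div}\hat k_v\big).$$
The one-form $\operatorname{div}\hat k_v$ is supported in $1<t<2$. We extend it smoothly to the torus, linearly in $v$, with the same support in time.

The tensor $h=h_v-k_v$ solves (2.2) on $\Sigma$ with control $c(v)$. Indeed, $Z_1=0$, and $h+g'(\varsigma\beta_v)=h_v-\mathcal L_{\varsigma X_v}g_{b_*}$ solves the linearized Einstein equation. Moreover $h$ has data $v$ and vanishes for $t\ge2$.

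Let $J_bc=\chi h^{\rm lin}[T_0]$ be the linear response to a control $c$ with zero data. By (Caus),
$$Sv+J_{b_*}c(v)=0\qquad(v\in E_0).\tag{6.1}$$

### A projection onto $E$

Let $v_1,\dots,v_p$ be a basis of a complement of $E_0$ in $E$. The one-forms $\operatorname{div}\hat h_{v_i}$ are analytic in $t$, so they are linearly independent on $(0,1)\times\Sigma$. Choose dual test fields $\Xi_i\in C_c^\infty((0,1)\times\operatorname{int}\Sigma)$. For arbitrary data $u$, let $h$ solve $L_{b_*}h=0$ with $h[0]=u$, and set
$$\pi_1u=\sum_i\Big(\int\Xi_i\cdot\operatorname{div}\hat h\Big)v_i .$$
Let $\pi_0u$ be the $\mathcal H^0$-orthogonal projection of $u-\pi_1u$ onto $E_0$. Then $\pi=\pi_0+\pi_1$ is a projection onto $E$, and $\pi_0,\pi_1$ map $\mathcal H^0$ continuously to $C^\infty$. Define
$$M_b=S_b-S\pi .$$

**Proposition 8.** *For each $\sigma>1$ there is $\alpha>0$ such that*
$$\|M_b^nu\|_1\le Ce^{-2\alpha n}\|u\|_\sigma$$
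*for all $n\ge0$ and all $b$ near $b_*$.*

*Proof. Decay at $b_*$.* Since $SE\subset E$, we have $(1-\pi)S\pi=0$. Therefore
$$M_{b_*}^n=S(1-\pi)S^{n-1}=S(1-\pi)S^{n-1}(1-\Pi),$$
and so $\|M_{b_*}^n\|_{\mathcal H^2\to\mathcal H^1}\to0$.

*Decay for nearby $b$.* We argue in the spirit of [KL]. Energy estimates give
$$\|(S_b-S_{b'})u\|_{k-1}\lesssim|b-b'|\,\|u\|_k\qquad(k\ge1).\tag{6.2}$$
Hence $\|M_b^j\|_{\mathcal H^2\to\mathcal H^1}$ is as small as we like for one large $j$ and all $b$ near $b_*$.

Put $x_n=\|M_b^nu\|_{X_b^2}$. Since $S\pi$ is smoothing, Proposition 6(ii) gives, for $n\ge j$,
$$x_{n+1}\le\tfrac12x_n+C\|M_b^nu\|_1\le\tfrac12x_n+\tfrac14x_{n-j}.$$
Also $x_n\lesssim\|u\|_3$ for $n\le j$. So there is $\alpha_0>0$ with
$$\|M_b^n\|_{\mathcal H^3\to\mathcal H^1}\le Ce^{-\alpha_0n}.\tag{6.3}$$

*Slow growth without loss.* By (2.3), $M_b^j-S_b(jT_0)$ is smoothing for every $j\ge1$. Proposition 6(i) therefore gives
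$$\|M_b^ju\|_1\le Cj^6\|u\|_1+C_j\|u\|_0 .$$
Given $\varepsilon>0$, choose $j$ with $2Cj^6\le e^{\varepsilon j}$. Let $P$ be the Fourier projection onto a sufficiently large ball. Then $A=M_b^j(1-P)$ has norm at most $e^{\varepsilon j}$ on $\mathcal H^1$, and $B=M_b^jP$ maps $\mathcal H^1$ to $\mathcal H^3$. The identity
$$M_b^{jn}=A^n+\sum_{i<n}M_b^{j(n-1-i)}BA^i$$
and (6.3) give $\|M_b^n\|_{\mathcal H^1\to\mathcal H^1}\le C_\varepsilon e^{\varepsilon n}$.

Interpolate this bound with (6.3), taking $\varepsilon$ small in terms of $\sigma$. ∎

## 7. Proof of Theorem 1

### Initial data

At $t=0$ let $g$ have spatial part $\bar g$ and the lapse and shift of $g_{b_0}$. The tensor $\bar k$ determines $\partial_tg_{ij}$. The condition $Z=0$ is then a uniquely solvable linear algebraic system for $\partial_tg_{0\mu}$. Exact Kerr–de Sitter data give $h[0]=0$.

Extend $h[0]$ to the torus by Stein's extension operator, and call the result $u_0$. Moser's estimates give $\|u_0\|_k\lesssim_k\delta_k$ for $k\ge s$. Put $\delta=\|u_0\|_s$.

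### The iteration

Given $(u_n,b_n)$, solve (2.1) on $[0,T_0]$ with parameter $b_n$, data $u_n$ and control $c_n=c(\pi_0u_n)$. Call the solution $h_n$, and set
$$u_{n+1}=\chi h_n[T_0],\qquad b_{n+1}=b_n+\beta_{\pi_0u_n}.$$
Note that $|c_n|+|b_{n+1}-b_n|\lesssim\|u_n\|_1$.

On $\Sigma$ the successive pieces form a single solution of (2.1) with a smooth control. By Lemma 3 it satisfies $Z=0$ and the Einstein equation for as long as the iteration is defined.

### The error in one step

Let $b$ be any parameter near $b_*$. By (6.1),
$$u_{n+1}=M_bu_n+F_n,\qquad F_n=(S_{b_n}-S_b)u_n+(J_{b_n}-J_{b_*})c_n+S\pi_1u_n+\chi(h_n-h_n^{\rm lin})[T_0].$$

The term $\pi_1u_n$ is small because of the gauge condition. The control vanishes for $t\le1$, so $Z=0$ gives
$$|\operatorname{div}_{g_{b_n}}\hat h_n|\lesssim|h_n|(|h_n|+|\partial h_n|)\quad\text{on }[0,1]\times\Sigma .$$
Test this against $\Xi_i$. Replace $h_n$ by $h_n^{\rm lin}$ using (5.2), and then replace $b_n$ by $b_*$ as in (6.2). We obtain
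$$|\pi_1u_n|\lesssim\|u_n\|_{s_1}\|u_n\|_{s_1-1}+|b_n-b_*|\,\|u_n\|_1 .$$
The other terms of $F_n$ are bounded by (6.2), the smoothness of $J_b$ in $b$, and (5.2). Altogether,
$$\|F_n\|_{s_1-1}\lesssim\|u_n\|_{s_1}\|u_n\|_{s_1-1}+|b_n-b|\,\|u_n\|_{s_1}+|b_n-b_*|\,\|u_n\|_1 .\tag{7.1}$$

### The top norm

Fix $k\ge s$ and $\varepsilon>0$. By (Caus), $u_{n+j}=\chi h[jT_0]$, where $h$ solves (2.1) with data $u_n$, with the concatenated controls, and without intermediate cutoffs. These controls lie in a finite-dimensional space depending only on $j$. By (5.1) their size is $O_j(\|u_n\|_1)$.

Choose $j$ with $C\langle jT_0\rangle^6+1\le e^{\varepsilon j}$. Then (5.3) and interpolation give
$$\|u_{n+j}\|_k\le e^{\varepsilon j}\|u_n\|_k+C_{k,\varepsilon}\|u_n\|_1,\tag{7.2}$$
provided $\|u_n\|_{s_1}$ is below a threshold depending on $k$ and $\varepsilon$.

### Closing the induction

Let $\alpha$ be given by Proposition 8 for $\sigma=s_1-1$. Interpolation gives
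$$\|u\|_{s_1}\le\|u\|_1^{\vartheta}\|u\|_s^{1-\vartheta},\qquad\|u\|_{s_1}\|u\|_{s_1-1}\le\|u\|_1^{1+\eta}\|u\|_s^{1-\eta},\tag{7.3}$$
where
$$\vartheta=\frac{s-s_1}{s-1},\qquad\eta=\frac{s+2-2s_1}{s-1}.$$
Both exponents lie in $(0,1)$ by the choice of $s_1$. Fix $\varepsilon=\alpha\min(\vartheta,\eta)$.

We claim that, for a large constant $D$ and for small $\delta$ and $\mathcal B$,
$$\|u_n\|_1\le D\delta e^{-\alpha n},\qquad\|u_n\|_{s_1}\le\delta^{1/2}\qquad\text{for all }n.\tag{7.4}$$

This holds for $n=0$. Assume it for $n<N$. Then $u_N$ is defined by Proposition 7, and
$$|b_n-b_N|\lesssim D\delta e^{-\alpha n}\qquad(n\le N).$$
Iterate (7.2) with $k=s$, and use (5.1) for the intermediate steps. This gives
$$\|u_n\|_s\lesssim D\delta e^{\varepsilon n}\qquad(n\le N).$$
By (7.3) and the choice of $\varepsilon$, for $n<N$ we have
$$\|u_n\|_{s_1}\lesssim D\delta,\qquad\|u_n\|_{s_1}\|u_n\|_{s_1-1}\lesssim(D\delta)^2e^{-\alpha n}.$$
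So (7.1) with $b=b_N$ gives
$$\|F_n\|_{s_1-1}\lesssim(D\delta+|b_0-b_*|)\,D\delta e^{-\alpha n}.$$

Now $u_N=M_{b_N}^Nu_0+\sum_{n<N}M_{b_N}^{N-1-n}F_n$. Proposition 8 yields
$$\|u_N\|_1\le C_1\delta e^{-2\alpha N}+C_2(D\delta+|b_0-b_*|)\,D\delta e^{-\alpha N},$$
with $C_1\ge1$ and $C_2$ independent of $D$ and $N$. Take $D=2C_1$. Then take $\delta$ and $\mathcal B$ so small that $C_2(D\delta+|b_0-b_*|)\le\frac12$.

This proves the first bound in (7.4) for $n=N$. The second follows from (7.3), which gives $\|u_N\|_{s_1}\le CD\delta\le\delta^{1/2}$. The induction is complete.

### Conclusion

The solution therefore exists on $[0,\infty)\times\Sigma$. The parameters converge to some $b_\infty$, with $|b_n-b_\infty|\lesssim\delta e^{-\alpha n}$.

Let $k\ge s$ and $\varepsilon>0$ now be arbitrary. The bounds above and (7.3) show that $\|u_n\|_{s_1}\to0$ exponentially, uniformly in the data. So (7.2) applies for all $n\ge n_0(k,\varepsilon)$, and (5.1) handles the first $n_0$ steps. Hence
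$$\|u_n\|_k\le C_{k,\varepsilon}e^{\varepsilon n}\|u_0\|_k .$$
Interpolate this with (7.4), and use (5.1) within each step. Finally,
$$g-g_{b_\infty}=h+(\tilde g-g_{b_\infty}),$$
and during step $n$ the last term is $O(\delta e^{-\alpha n})$ with all derivatives. Renaming $\alpha/T_0$ as $\alpha$ gives (1.1). ∎
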